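\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{On the $K$-theory of surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\zq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\po}{P^{\circ}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\bop}{\bigoplus}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a finite field. We show that
the higher Chow group $CH_0(X,1)$ is torsion. It follows that $K_1(X)$ is
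finite when $X$ is a surface, which is Parshin's conjecture for $K_1$ of
surfaces, and that Bass's finite generation conjecture holds for $K_1$ of
regular schemes of dimension two over a finite field. We also obtain
results on $K_1$ and $K_2$ of an arbitrary curve over a global function
field. The proof is a second moment computation with the pairs of
hyperplane sections that meet only in rational points.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Bass \cite{bass} conjectured that the $K$-groups of a regular scheme of
finite type over $\zz$ are finitely generated. For a smooth projective
variety $X$ over a finite field, Parshin's conjecture predicts further
that $K_i(X)\otimes\zq=0$ for $i>0$ (see \cite{geisser}). Both statements
are true for curves over finite fields, by theorems of Quillen
\cite{grayson} and Harder \cite{harder}. Surfaces, and with them curves
over global fields, have resisted already in the case $i=1$.

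The earlier work is of three kinds. Soul\'e \cite{soule} and Kahn
\cite{kahn} proved Parshin's conjecture for varieties whose motives are
built from curves; for a general surface no such description is known.
\'Etale methods determine $K_1$ of every smooth projective surface over a
finite field up to a uniquely divisible group \cite{ctr,gs,ky2}. That group
is invisible with finite coefficients, and its vanishing remains a
conjecture in the recent papers \cite{gkr,hs}. Finally, Knudson
\cite{knudson} studied the coordinate ring $A$ of an affine elliptic curve
through the homology of $GL_2(A)$, and pointed to $GL_3(A)$ as the place to
look for its nonconstant $K$-theory. Wendt \cite{wendt} analyzed $GL_3(A)$
and exhibited $SK_1(A)$ as the cokernel of a differential, which he left
undetermined. Over a global field this cokernel is essentially the unknown
part of $K_1$ of a two-dimensional scheme.

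Our setting is as follows. For a scheme $Y$ of finite type over a field
$k$, write $Y_{(i)}$ for the set of points of dimension $i$. The homology
in the middle of the complex
\begin{equation}\label{gersten}
\bop_{y\in Y_{(2)}}K_2(k(y))\stackrel{\partial}{\lra}
\bop_{y\in Y_{(1)}}k(y)^\times\stackrel{\dv}{\lra}\bop_{y\in Y_{(0)}}\zz,
\end{equation}
where $\partial$ is the tame symbol, is the higher Chow group $CH_0(Y,1)$.
If $Y$ is a smooth surface, it is the group $H^1(Y,\cK_2)$. We prove the
following.

\begin{theorem}\label{mainthm}
Let $X$ be a smooth projective variety, of any dimension, over an algebraic
extension of a finite field. Then $CH_0(X,1)$ is a torsion group.
\end{theorem}

This is the degree one case of Parshin's conjecture for zero-cycles
\cite{geisser}. It removes the uniquely divisible group mentioned above.

\begin{cor}\label{parshin}
If $X$ is a smooth projective surface over a finite field, then $K_1(X)$ is
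finite.
\end{cor}

\begin{cor}\label{bassconj}
If $Y$ is a regular scheme of finite type over a finite field and
$\dim Y\le 2$, then $K_1(Y)$ is finitely generated. If moreover
$Y=\Spec R$, then $GL_n(R)$ is finitely generated for every $n\ge 3$.
\end{cor}

For a smooth projective curve $C$ over a field $K$, let $V(C)$ be the kernel
of the norm $SK_1(C)\to K^\times$. Bloch \cite{bloch} introduced this group
over number fields, where it was conjectured to be torsion; see also the
conjecture of Vaserstein recalled in \cite{wendt}.

\begin{cor}\label{vc}
Let $C$ be a smooth projective geometrically connected curve over a global
function field. Then $V(C)$ is torsion and has no nonzero divisible
subgroup.
\end{cor}

We also show that $K_2(C)\otimes\zq$ has at least its conjectured dimension.
For elliptic curves this lower bound is due to Kondo and Yasuda \cite{ky1},
who used Drinfeld modular curves.

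\medskip

\noindent{\bf Remark.} We obtain no information about the kernel of the tame
symbol. Thus the question raised in \cite{knudson}, whether
$K_2(C)\otimes\zq$ is finite dimensional, is not settled here. Our arguments
are confined to positive characteristic.

\medskip

The corollaries are deduced in Sections \ref{fingen} and \ref{funfld}, and
the remaining sections prove Theorem \ref{mainthm}. The idea is this. On a
surface over $\overline{\ff}_p$, a class of infinite order would be detected
by a real function $c(C,x)$ of a curve $C$ and a point $x\in C$. Each pair of
hyperplane sections imposes a linear relation on $c$. Over a large finite
field a positive proportion of these pairs meet only in rational points
(Section \ref{split}). Such pairs give far more relations than there are
unknowns, and a second moment computation shows that the system has only
the obvious solutions (Section \ref{flags}).

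The use of positivity on a finite set to kill a rational homology group goes
back to Garland \cite{garland}. Keeping only the relations that split into
small primes is the principle of index calculus algorithms. Quasirandomness
is derived from the Lang--Weil estimate much as in Tao's work \cite{tao}.

\section{Finite Generation}\label{fingen}

The complex (\ref{gersten}) is covariant for proper morphisms and
contravariant for finite flat ones \cite{rost}. For a finite flat morphism of
constant degree, pullback followed by pushforward is multiplication by the
degree. A closed subscheme $Z\subset Y$ with complement $U$ gives an exact
sequence
\begin{equation}\label{loc}
CH_0(Z,1)\lra CH_0(Y,1)\lra CH_0(U,1)\lra CH_0(Z).
\end{equation}
In this section the ground field is finite.

\begin{prop}\label{finite}
If $X$ is a smooth projective surface, then $CH_0(X,1)$ is isomorphic to the
finite group $H^2_{\text{\rm\'et}}(X,\zq/\zz(2))$.
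\end{prop}

\begin{proof}
We have $CH_0(X,1)=H^3(X,\zz(2))$. By the theorems of Merkurjev--Suslin
\cite{ms} and Geisser--Levine \cite{gl}, motivic and \'etale cohomology with
coefficients in $\zq/\zz(2)$ agree in degree two. Hence there is an exact
sequence
$$0\lra H^2(X,\zz(2))\otimes\zq/\zz\lra H^2_{\text{\'et}}(X,\zq/\zz(2))
\lra CH_0(X,1)_{\rm tors}\lra 0.$$
The middle group is finite, as a consequence of the Weil conjectures
\cite{ctss,gs}. The group on the left is divisible and therefore zero. Now
apply Theorem \ref{mainthm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{parshin}]
The Brown--Gersten--Quillen spectral sequence \cite{quillen} filters $K_1(X)$
by subquotients of $H^0(X,\cK_1)$, $H^1(X,\cK_2)$ and $H^2(X,\cK_3)$. The
first of these is the finite group ${\mathcal O}(X)^\times$. The third is
$CH^3(X,1)$, which is also isomorphic to ${\mathcal O}(X)^\times$
\cite{akhtar,ks}. The second is finite by Proposition \ref{finite}.
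\end{proof}

\begin{proof}[Proof of Corollary \ref{bassconj}]
The groups $G_0$ and $G_1$ of a scheme of finite type of dimension at most
one are finitely generated, by \cite{grayson} and localization. We may
therefore take $Y$ to be an integral surface. By resolution of singularities
for surfaces, a dense open subset $U\subset Y$ is also open and dense in a
smooth projective surface $X$. The exact sequences
$$K_1(X)\to K_1(U)\to G_0(X-U),\qquad G_1(Y-U)\to K_1(Y)\to K_1(U)$$
and Corollary \ref{parshin} show that $K_1(Y)$ is finitely generated.

A finitely generated algebra $R$ of dimension at most two over a finite field
has stable rank at most two \cite[\S17]{vs}. So $GL_n(R)/E_n(R)\cong K_1(R)$
for $n\ge3$ \cite{vaserstein}. The group $E_n(R)$ is finitely generated for
$n\ge 3$ by the commutator relations among elementary matrices.
\end{proof}

Here are two consequences in higher dimensions.

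\begin{cor}
For every separated scheme $Y$ of finite type over a finite field, the space
$CH_0(Y,1)\otimes\zq$ is finite dimensional.
\end{cor}

\begin{proof}
We use induction on the dimension. The space $CH_0(Z)\otimes\zq$ is finite
dimensional for every $Z$, since two closed points of an irreducible variety
lie on an irreducible curve, and the Jacobian of a curve has finitely many
rational points. By (\ref{loc}), the assertion for $Y$ is then equivalent to
the assertion for any dense open subset. We may thus assume $Y$ integral. By
de Jong's theorem \cite{dejong}, a dense open subset of $Y$ has a finite flat
cover $U'$ which is open in a smooth projective variety. The assertion holds
for $U'$ by Theorem \ref{mainthm}, and it descends by pushforward.
\end{proof}

\begin{cor}
If $X$ is a smooth projective geometrically uniruled threefold over a finite
field, then $K_1(X)\otimes\zq=0$.
\end{cor}

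\begin{proof}
We must show that $CH^j(X,1)$ is torsion for $1\le j\le4$. For $j=1$ and
$j=4$ it is generated by multiplicative groups of finite fields, and $j=3$ is
Theorem \ref{mainthm}. For $j=2$ we may pass to the algebraic closure. Since
$X$ is uniruled, its zero-cycles are supported on a surface. By \cite{bs}, a
multiple of the diagonal is a sum of cycles supported on $S\times X$ and on
$X\times D$, where $S$ and $D$ are surfaces. Choose smooth projective
alterations $S'$ and $D'$ of these. The identity of $CH^2(X,1)\otimes\zq$ is
then the sum of a map factoring through $CH^2(S',1)\otimes\zq$ and a map
factoring through $CH^1(D',1)\otimes\zq$. Both spaces vanish.
\end{proof}

\section{The Function Field Case}\label{funfld}

Let $K$ be the function field of a smooth projective curve over a finite
field, and let $C$ be a smooth projective geometrically connected curve over
$K$. Choose a regular projective model $\cC$ of $C$. It is a smooth projective
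surface over the finite field. Denote by $\cC_v$ its fiber at a place $v$ of
$K$. The vertical curves and the closed points span a subcomplex of
(\ref{gersten}) for $\cC$, and we obtain an exact sequence
\begin{multline}\label{curveloc}
H^0(C,\cK_2)\lra\bop_vCH_0(\cC_v,1)\lra CH_0(\cC,1)\\
\lra SK_1(C)\lra\bop_vCH_0(\cC_v).
\end{multline}
The group $CH_0(\cC,1)$ is finite by Proposition \ref{finite}.

\begin{proof}[Proof of Corollary \ref{vc}]
The degree of the image of an element of $SK_1(C)$ in $CH_0(\cC_v)$ is the
valuation of its norm at $v$. So $V(C)$ maps to the direct sum of the groups
of zero-cycles of degree zero on the fibers. These groups are finite because
the fibers are connected projective curves over finite fields. The kernel of
the map is finite by (\ref{curveloc}), and both assertions follow.
\end{proof}

\begin{cor}
Let $E$ be an elliptic curve over $K$ and let $A$ be the coordinate ring of
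$E-\{\infty\}$. Then $SK_1(A)$ is torsion, and the determinant induces an
isomorphism $H_1(GL_n(A),\zq)\cong K^\times\otimes\zq$ for $n\ge3$.
\end{cor}

\begin{proof}
The point $\infty$ splits the norm, so $SK_1(A)\cong V(E)$ by localization.
Since $A$ is a Dedekind domain,
$H_1(GL_n(A),\zz)=K_1(A)=K^\times\oplus SK_1(A)$ for $n\ge3$.
\end{proof}

In particular, the differential in \cite{wendt} whose cokernel is $SK_1(A)$ is
rationally surjective over every global function field.

Let $\Gamma_v$ be the graph whose vertices are the irreducible components and
the singular closed points of the reduced fiber at $v$, with one edge for each
closed point of the normalization lying over a singular point. Up to torsion,
a function on a component is the same as a divisor of degree zero on its
normalization. Hence $CH_0(\cC_v,1)\otimes\zq\cong H_1(\Gamma_v,\zq)$.

\begin{cor}
The boundary map $K_2(C)\to\bop_vCH_0(\cC_v,1)$ has finite cokernel.
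Consequently
$$\dim K_2(C)\otimes\zq\ \ge\ \sum_v\dim H_1(\Gamma_v,\zq).$$
\end{cor}

\begin{proof}
The map $K_2(C)\to H^0(C,\cK_2)$ is onto by localization. Now use
(\ref{curveloc}).
\end{proof}

\noindent{\bf Remark.} For an elliptic curve the right side is the number of
places of split multiplicative reduction, as in the Bloch--Grayson prediction
discussed in \cite{knudson}. Parshin's conjecture for $K_2(\cC)$ would give
equality for every $C$.

\section{Split Hyperplane Sections}\label{split}

In this section and the next, $k=\overline{\ff}_p$ and $X$ is a smooth
connected projective surface over $k$. Let $L$ be the sixth power of a very
ample line bundle. Then
\begin{equation}\label{jets}
H^0(X,L)\lra H^0(Z,L|_Z)\quad\text{is onto if $Z\subset X$ has length at
most $7$.}
\end{equation}
Let $P=|L|$, a projective space of dimension $N$, and embed $X$ in $\pp^N$ so
that the members of $P$ are the hyperplane sections. Let $\po\subset P$ be the
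open set of smooth members. They are connected, hence irreducible. Put
$n=L\cdot L$.

Fix a finite set $\cY$ of smooth irreducible curves on $X$. Fix also a model
of $X$, $L$ and the curves in $\cY$ over a finite subfield of $k$. The letter
$F$ denotes a variable finite extension of this subfield, with $q$ elements.
The symbols $o$ and $O$ refer to $q\to\infty$. They are uniform in everything
except $X$, $L$ and $\cY$. For example, Weil's bound gives
$|Y(F)|=(1+o(1))q$ for all $Y\in\cY\cup\po(F)$.

We say that $B\in\po(F)$ {\em splits on} a smooth curve $Y$ if $B\cap Y$
consists of $L\cdot Y$ distinct points, all rational over $F$. The
intersection is then transversal.

\begin{prop}\label{count}
Let $Y_1,\dots,Y_r$, with $0\le r\le3$, be distinct curves in
$\cY\cup\po(F)$. Let $\Sigma\subset X(F)$ be a set of $s\le3$ points, and put
$m_i=L\cdot Y_i-|\Sigma\cap Y_i|$. The number of $B\in\po(F)$ which contain
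$\Sigma$ and split on every $Y_i$ is
$$(1+o(1))\,\frac{q^{N-s}}{m_1!\cdots m_r!}.$$
\end{prop}

This is the usual uniform position argument, with base points allowed. See
\cite{entin} for counts of this kind and for their history.

\begin{proof}
We first work over $k$. Note that $m_i\ge3$. By (\ref{jets}), the members of
$P$ through $\Sigma$ form a linear subspace $P_\Sigma$ of dimension $N-s$. If
$B\in P_\Sigma$ does not contain $Y_i$, write
$$B|_{Y_i}=(\Sigma\cap Y_i)+R_i(B),$$
where $R_i(B)$ is an effective divisor of degree $m_i$.

Let $U\subset P_\Sigma$ be the open set of smooth members transversal to every
$Y_i$. By (\ref{jets}), being singular at a given point imposes three
conditions on $P_\Sigma$ if the point is outside $\Sigma$, and two if it is in
$\Sigma$. Tangency to $Y_i$ at a given point imposes two conditions and one
condition, respectively. So $U$ is not empty.

Let $T_i\subset P_\Sigma\times Y_i$ be the scheme of pairs $(B,y)$ such that
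the equation of $B$ vanishes on the divisor $(\Sigma\cap Y_i)+y$ of $Y_i$. By
(\ref{jets}) it is a projective bundle over $Y_i$, so it is smooth. Where $B$
does not contain $Y_i$, the map $T_i\to P_\Sigma$ is finite and flat with
fiber $R_i(B)$. It is \'etale over $U$. Let
$$G\subset S_{m_1}\times\cdots\times S_{m_r}$$
be the joint monodromy group of the $T_i$ over $U$. We claim that $G$ is the
full product.

The analogous scheme of triples $(B,y,y')$ with $y\ne y'$ is a projective
bundle over the complement of the diagonal in $Y_i\times Y_i$, so it is
irreducible. Hence $G$ is doubly transitive on the sheets of $T_i$.

Next choose a point $y\in Y_i$ outside $\Sigma$ and outside the other curves.
Consider the linear space of members of $P_\Sigma$ tangent to $Y_i$ at $y$.
Contact of order three at $y$ is one further condition. A multiple point of
some $R_j$ at a given point $z\ne y$ imposes two further conditions, and $z$
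varies on a curve. These conditions involve subschemes of length at most $7$,
so (\ref{jets}) applies. It follows that a general member $B_0$ of this linear
space contains no $Y_j$, that $y$ is a double point of $R_i(B_0)$, and that
the divisors $R_j(B_0)$ have no other multiple point.

Over the strict henselization of $P_\Sigma$ at $B_0$, the disjoint union of
the $T_j$ therefore breaks up into sections and a single piece of degree two.
That piece is a strict henselization of the smooth variety $T_i$, so it is
integral. Its generic fiber is \'etale because $U$ is not empty. Thus $G$
contains an element which is a transposition in $S_{m_i}$ and trivial in the
other factors. By double transitivity $G$ contains $S_{m_i}$. This proves the
claim.

Let $W$ be the variety of members $B\in U$ together with an ordering of the
points of each $R_i(B)$. It is defined over $F$ and has dimension $N-s$. By
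the claim it is geometrically irreducible. As the $Y_i$ and $\Sigma$ vary,
these varieties occur as fibers of a fixed morphism of schemes of finite type.
So the Lang--Weil estimate \cite{lw} gives $|W(F)|=(1+O(q^{-1/2}))q^{N-s}$
uniformly. Each $B$ to be counted contributes exactly $m_1!\cdots m_r!$
rational points to $W$, and all rational points arise in this way.
\end{proof}

\section{Functions on Flags}\label{flags}

The following result is the heart of the paper.

\begin{theorem}\label{rigid}
Let $c(A,x)$ be a real function of a curve $A\in\po(k)$ and a point
$x\in A(k)$. Suppose that
\begin{equation}\label{relation}
\sum_{x\in A\cap B}c(A,x)=\sum_{x\in A\cap B}c(B,x)
\end{equation}
whenever $A,B\in\po(k)$ meet transversally. Then $c(A,x)$ depends only on $x$.
\end{theorem}

We shall use the Schur test in this form. If $(e_{ij})$ is a real symmetric
matrix, the inequality $2|u_iu_j|\le u_i^2+u_j^2$ gives
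\begin{equation}\label{schur}
\Bigl|\sum_{i,j}e_{ij}u_iu_j\Bigr|\le\sum_iu_i^2\sum_j|e_{ij}|.
\end{equation}

\begin{proof}
Let $I$ be the finite set of pairs $(A,x)$ with $A\in\po(F)$ and $x\in A(F)$.
It suffices to prove the assertion for the restriction of $c$ to $I$, for all
large $F$. From now on all curves are in $\po(F)$ and all points are rational
over $F$.

Adding a function of $x$ to $c$ preserves (\ref{relation}). So we may assume
that
\begin{equation}\label{meanzero}
\sum_{A\ni x}c(A,x)=0\qquad\text{for every }x\in X(F),
\end{equation}
and we must show that $c$ vanishes on $I$. Put
$$\|c\|^2=\sum_{(A,x)\in I}c(A,x)^2,\qquad \mu(A)=\sum_{x\in A(F)}c(A,x),$$
$$Q=\frac{q^{N-1}}{(n-1)!},\qquad\varepsilon=\frac{n-1}{q}.$$
Write $A\sim B$ if $B$ splits on $A$. This relation is symmetric. For
$A\sim B$ let
$$S(A,B)=\sum_{x\in A\cap B}c(A,x).$$
Then (\ref{relation}) says that $S(A,B)=S(B,A)$. Summing over ordered pairs,
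we get
\begin{equation}\label{twosums}
\sum_{A\sim B}S(A,B)^2=\sum_{A\sim B}S(A,B)S(B,A).
\end{equation}
We show that the left side is at least $(1-o(1))Q\|c\|^2$ and that the right
side is $o(Q)\|c\|^2$. This forces $c=0$ for large $q$.

\medskip

\noindent{\em Step 1: the left side.} For $y,y'\in A(F)$, let $\nu_A(y,y')$
be the number of $B\sim A$ through $y$ and $y'$. By Proposition \ref{count},
\begin{equation}\label{nu}
\nu_A(y,y)=(1+o(1))Q,\qquad\nu_A(y,y')=(1+o(1))Q\varepsilon\quad(y\ne y').
\end{equation}
So the matrix $\nu_A(y,y')-Q(\delta_{yy'}+\varepsilon)$ has absolute row sums
$o(Q)$. By (\ref{schur}),
\begin{align*}
\sum_{A\sim B}S(A,B)^2&=\sum_A\sum_{y,y'}\nu_A(y,y')\,c(A,y)c(A,y')\\
&=Q\|c\|^2+Q\varepsilon\sum_A\mu(A)^2+o(Q)\|c\|^2\\
&\ge(1-o(1))Q\|c\|^2.
\end{align*}

\noindent{\em Step 2: curves through a fixed point.} For $(B,x)\in I$ put
$$R(B,x)=\sum_{A\ni x,\ A\sim B}S(A,B).$$
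The right side of (\ref{twosums}) equals $\sum_{(B,x)\in I}c(B,x)R(B,x)$. By
the Cauchy--Schwarz inequality it is enough to prove that
\begin{equation}\label{goal}
\sum_{(B,x)\in I}R(B,x)^2=o(Q^2)\|c\|^2.
\end{equation}

Fix $x\in X(F)$, and let $I_x$ be the set of $(A,y)\in I$ with $x\in A$.
Define a symmetric matrix $M$ indexed by $I_x$ by
$$M\bigl((A,y),(A',y')\bigr)
=\#\{B:\ x,y,y'\in B,\ B\sim A,\ B\sim A'\}.$$
Expanding the square gives
$$\sum_{B\ni x}R(B,x)^2
=\sum_{(A,y),(A',y')\in I_x}M\bigl((A,y),(A',y')\bigr)\,c(A,y)c(A',y').$$
Let $w_x(x)=1$ and $w_x(y)=\varepsilon$ for $y\ne x$. We compare $M$ with the
matrix of rank one
$$M_0\bigl((A,y),(A',y')\bigr)=Q^2q^{1-N}w_x(y)w_x(y').$$

Consider the row indexed by $(A,y)$. To sum $M$ along it, choose first $B$,
then a curve $A'\sim B$ through $x$, and then one of the $n$ points $y'$ of
$A'\cap B$. By (\ref{nu}) the sum is $(1+o(1))nQ^2w_x(y)$. The sum of $M_0$
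along the row has the same form, since there are $(1+o(1))q^{N-1}$ curves $A'$
through $x$ and $\sum_{y'\in A'(F)}w_x(y')=n+o(1)$ for each of them.

Call a column $(A',y')$ {\em exceptional} for this row if
\begin{itemize}
\item[(a)] $A'=A$; or
\item[(b)] $y\ne x$ and $y\in A'$; or
\item[(c)] $A'\ne A$, $y'\ne x$ and $y'\in A$.
\end{itemize}
Cases (a) and (b) involve only $O(q^{N-2})$ curves $A'$. In case (c) each $A'$
contributes at most $n$ points $y'$, each of weight $\varepsilon$. So the
exceptional columns carry a fraction $O(1/q)$ of the row sum of $M_0$.

For any other column, apply Proposition \ref{count} to the two curves $A,A'$
and the set $\Sigma=\{x,y,y'\}$. Here $\Sigma\cap A=\{x,y\}$ and
$\Sigma\cap A'=\{x,y'\}$, and the result is $M=(1+o(1))M_0$. Both matrices are
nonnegative and their row sums agree asymptotically. Hence the exceptional
columns also carry a fraction $o(1)$ of the row sum of $M$. Altogether, the
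sum of $|M-M_0|$ along the row is $o(Q^2)w_x(y)$.

By (\ref{meanzero}),
$$\sum_{(A,y)\in I_x}w_x(y)c(A,y)
=(1-\varepsilon)\sum_{A\ni x}c(A,x)+\varepsilon\sum_{A\ni x}\mu(A)
=\varepsilon\sum_{A\ni x}\mu(A).$$
So (\ref{schur}) yields
\begin{multline}\label{fixedx}
\sum_{B\ni x}R(B,x)^2
=Q^2q^{1-N}\varepsilon^2\Bigl(\sum_{A\ni x}\mu(A)\Bigr)^2\\
+o(Q^2)\sum_{(A,y)\in I_x}w_x(y)c(A,y)^2.
\end{multline}

\noindent{\em Step 3: summing over the point.} For each $(A,y)\in I$ we have
$\sum_{x\in A(F)}w_x(y)=O(1)$. So the error terms in (\ref{fixedx}) add up to
$o(Q^2)\|c\|^2$.

For the main terms, regard the curves $A$ as hyperplanes and enlarge the range
of $x$ from $X(F)$ to $\pp^N(F)$. A hyperplane has $q^{N-1}$ more rational
points than the intersection of two distinct hyperplanes. Also
$\sum_A\mu(A)=0$ by (\ref{meanzero}). Therefore
$$\sum_{x\in X(F)}\Bigl(\sum_{A\ni x}\mu(A)\Bigr)^2
\le\sum_{x\in\pp^N(F)}\Bigl(\sum_{A\ni x}\mu(A)\Bigr)^2
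=q^{N-1}\sum_A\mu(A)^2.$$
By the Cauchy--Schwarz inequality, $\sum_A\mu(A)^2=O(q)\|c\|^2$. The main
terms thus add up to $O(Q^2\varepsilon^2q)\|c\|^2=O(Q^2/q)\|c\|^2$. This
proves (\ref{goal}), and the theorem.
\end{proof}

To pass from hyperplane sections to other curves we need a simpler statement
of the same kind. Let $Y_1,Y_2,Y_3$ be distinct smooth irreducible curves on
$X$, with union $Y$. Let $Y_i^\circ$ be the set of points of $Y_i$ lying on
neither of the other two curves, and let $Y^\circ$ be the union of the
$Y_i^\circ$. Call $B\in\po(k)$ {\em admissible} if it is transversal to each
$Y_i$ and $B\cap Y\subset Y^\circ$.

\begin{prop}\label{curves}
Let $g$ be a real function on $Y^\circ(k)$. If $\sum_{y\in B\cap Y}g(y)$ has
the same value for all admissible $B$, then $g$ is constant on each
$Y_i^\circ(k)$.
\end{prop}

\begin{proof}
Take $\cY=\{Y_1,Y_2,Y_3\}$, and let $F$ be so large that the finitely many
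points of $Y-Y^\circ$ are rational. Subtracting a constant from $g$ on each
$Y_i^\circ$ preserves the hypothesis. So we may assume that $g$ has sum zero
on each $Y_i^\circ(F)$. Let $\kappa$ be the common value of the sums, and let
$\|g\|$ be the maximum of $|g|$ on $Y^\circ(F)$.

Fix $y\in Y_i^\circ(F)$. Consider the admissible $B\in\po(F)$ which pass
through $y$ and split on all three curves, and put
$m_j=L\cdot Y_j-\delta_{ij}$. By Proposition \ref{count} there are
$(1+o(1))q^{N-1}/(m_1!\,m_2!\,m_3!)$ of them. The proportion passing through
another given point $y'\in Y_j^\circ(F)$ is $(1+o(1))m_j/q$. In both counts,
the members meeting $Y-Y^\circ$ are negligible by (\ref{jets}). Averaging the
hypothesis over these $B$ gives
$$\kappa=g(y)+\sum_j\ \sum_{y'\in Y_j^\circ(F)-\{y\}}
(1+o(1))\frac{m_j}{q}\,g(y')=g(y)+o(1)\|g\|.$$
Averaging in turn over $y\in Y_i^\circ(F)$ gives $\kappa=o(1)\|g\|$. Hence
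$\|g\|=o(1)\|g\|$, and $g$ vanishes on $Y^\circ(F)$ when $q$ is large.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{proof}

The complex (\ref{gersten}) over $\overline{\ff}_p$ is the direct limit of the
complexes over finite extensions of the ground field, and pullback to a finite
extension has torsion kernel on homology. So we may assume that
$k=\overline{\ff}_p$. We write a cycle in the middle term of (\ref{gersten})
as $\xi=\sum_i(C_i,f_i)$, where $C_i\subset X$ is an integral curve,
$f_i\in k(C_i)^\times$, and $\sum_i\dv f_i=0$ on $X$.

\begin{lemma}\label{surface}
There are a smooth connected projective surface $S$, a morphism $S\to X$, and
a cycle $\xi'$ on $S$, involving only smooth curves, whose pushforward is
$\xi$.
\end{lemma}

\begin{proof}
Let $\widetilde C_i$ be the normalization of $C_i$. Suppose that $x\in X$ lies
under a zero or pole of some $f_i$. Let $y_1,\dots,y_t$ be all the zeros and
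poles above $x$ on the disjoint union of the $\widetilde C_i$, and let
$e_1,\dots,e_t$ be their orders. Then $\sum_je_j=0$. Take a projective line
$\ell_x$ and glue $t$ distinct points of it transversally to $y_1,\dots,y_t$.
There is a function $g_x$ on $\ell_x$ with divisor $-\sum_je_jy_j$.

Doing this for every such $x$ produces a projective curve $Z$ with smooth
components and only ordinary double points. There is a morphism $Z\to X$ which
contracts $\ell_x$ to $x$. Together with a projective embedding of $Z$, it
embeds $Z$ in $X\times\pp^m$ for some $m\ge3$.

A reduced curve whose embedding dimension is everywhere at most two, in a
smooth projective variety of dimension at least three, lies on a smooth
hypersurface section \cite[Theorem 7]{ak}. Applying this repeatedly gives a
smooth connected projective surface $S$ with $Z\subset S\subset X\times\pp^m$.
Take $\xi'=\sum_i(\widetilde C_i,f_i)+\sum_x(\ell_x,g_x)$. This is a cycle on
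$S$, and the terms on contracted curves have pushforward zero.
\end{proof}

We may therefore assume that $X$ is a smooth connected projective surface and
that the $C_i$ are smooth. Suppose that the class of $\xi$ has infinite order.
Then there is a homomorphism
$$\lambda:\bop_Ck(C)^\times\lra\rr$$
which vanishes on tame symbols and has $\lambda(\xi)\ne0$.

Let $C$ be a smooth irreducible curve on $X$. Since $k^\times$ is torsion, the
restriction of $\lambda$ to $k(C)^\times$ factors through the group of
principal divisors. Since $\rr$ is divisible, it extends to all divisors on
$C$. So there are real numbers $c(C,x)$, for $x\in C(k)$, such that
$\lambda(C,f)=\sum_x\ord_x(f)\,c(C,x)$. In particular
\begin{equation}\label{nonzero}
\sum_i\ \sum_{x\in C_i(k)}\ord_x(f_i)\,c(C_i,x)\ne0.
\end{equation}

For distinct smooth irreducible curves $C$ and $C'$, define
$$\langle C,C'\rangle
=\sum_{x\in C\cap C'}(C\cdot C')_x\,\bigl(c(C,x)-c(C',x)\bigr),$$
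where $(C\cdot C')_x$ is the local intersection number. Extend this
antisymmetric pairing bilinearly to pairs of divisors with smooth components
and no common component. If $\dv f$ and $\dv g$ form such a pair, the tame
symbol of $\{g,f\}$ is
$$\sum_C\ord_C(f)\,(C,g|_C)-\sum_C\ord_C(g)\,(C,f|_C).$$
Applying $\lambda$, we find that
\begin{equation}\label{recip}
\langle\dv f,\dv g\rangle=0.
\end{equation}

We use only (\ref{nonzero}) and (\ref{recip}) from now on. Both are unaffected
if we add to $c(C,x)$ a function of $C$ alone, since a principal divisor has
degree zero on every curve. Both are also unaffected if we add a function of
$x$ alone, since $\xi$ is a cycle and the pairing does not change. We make one
modification of each kind.

Take $L$, $n$ and $\po$ as in Section \ref{split}. Fix $A_0\in\po(k)$. Put
$\beta(A_0)=0$, and $\beta(A)=\langle A,A_0\rangle$ for the other
$A\in\po(k)$. For $A\ne B$ in $\po(k)$ let
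$$t(A,B)=\langle A,B\rangle-\beta(A)+\beta(B).$$
Then $t$ is antisymmetric and vanishes if either argument is $A_0$. For
distinct $A_0,A,B,B'$, equation (\ref{recip}) gives
$\langle A-A_0,B-B'\rangle=0$, that is, $t(A,B)=t(A,B')$. Thus
$t(A,B)=\tau(A)$ for some function $\tau$, as long as $A,B\ne A_0$. By
antisymmetry $\tau(A)=-\tau(B)$ for any two distinct such curves. Considering
three curves shows that $\tau=0$. Hence
$\langle A,B\rangle=\beta(A)-\beta(B)$.

Subtract $\beta(A)/n$ from $c(A,x)$ for each $A\in\po(k)$. Now
$\langle A,B\rangle=0$ for all $A\ne B$ in $\po(k)$, which gives
(\ref{relation}). By Theorem \ref{rigid}, there is a function $\alpha$ on
$X(k)$ with $c(A,x)=\alpha(x)$ for all $A\in\po(k)$ and $x\in A(k)$. Subtract
$\alpha(x)$ from $c(C,x)$ for every smooth curve $C$. We have arranged that
\begin{equation}\label{vanish}
c(B,x)=0\qquad\text{for all }B\in\po(k),\ x\in B(k).
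\end{equation}

Finally, let $C$ be any smooth irreducible curve on $X$ and let
$y_1,y_2\in C(k)$. For large $m$, both $L^m$ and $L^m(C)$ are very ample. By
Bertini's theorem they have smooth irreducible members $C'$ and $C''$ which
avoid $y_1$ and $y_2$. The three curves $Y_1=C$, $Y_2=C'$, $Y_3=C''$ are
distinct, and $D=C+C'-C''$ is principal. Define $g$ on $Y^\circ(k)$ to be
$c(C,\cdot)$ on $Y_1^\circ$, $c(C',\cdot)$ on $Y_2^\circ$, and
$-c(C'',\cdot)$ on $Y_3^\circ$. For admissible $B$, equation (\ref{vanish})
gives
$$\langle D,B\rangle=\sum_{y\in B\cap Y}g(y).$$
By (\ref{recip}) the left side is independent of $B$. Proposition
\ref{curves} now shows that $c(C,y_1)=c(C,y_2)$.

Thus $c(C,\cdot)$ is constant for every smooth irreducible curve $C$. Each
$\dv f_i$ has degree zero, so the sum in (\ref{nonzero}) vanishes. This
contradiction shows that the class of $\xi$ is torsion. \qed

\end{document}
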